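\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbb P}
\newcommand{\sO}{\mathcal O}
\newcommand{\ts}{\otimes}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ex}{Ex}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\title{RC-positivity, holomorphic sectional curvature and rationality}
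\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Yang proved that a compact K\"ahler manifold with positive holomorphic sectional curvature is projective and rationally connected. We show that the volume of the metric controls much more of the birational type. Suppose that the pointwise minimum of the holomorphic sectional curvature has mean value at least $2$. If the volume exceeds $99/100$ of the Fubini--Study volume, then the manifold is rational, whatever its dimension. Conversely, every rational manifold has a modification carrying such a metric. This characterizes rationality by curvature. Moreover, in each dimension, any positive lower bound on the volume implies birational boundedness. We prove parallel results for RC-positive twists of the tangent bundle.
\end{abstract}
\maketitle

\section{Introduction}

In this paper, we use curvature to distinguish rational manifolds among rationally connected ones. Our starting point is the work of Yang \cite{Yang18}. He proved that a compact K\"ahler manifold $X$ is projective and rationally connected if all the bundles $\Lambda^pT_X$ are RC-positive, and deduced Yau's conjecture that positive holomorphic sectional curvature has the same consequence. The projective case is due to Heier--Wong \cite{HW}, and Zhang--Zhang \cite{ZZ} extended the theorem to quasi-positive curvature. Rational connectedness is now known to be equivalent to mean curvature positivity of $T_X$ \cite{LZZ}, and to its uniform RC-positivity \cite{QSZ}. These sign conditions on $T_X$ therefore cannot detect any finer property.

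Yau also asked whether holomorphic sectional curvature can be used to characterize \emph{rationality}; see \cite[Problem~67]{Yau93} and the account in \cite{Zh}. For surfaces this is settled by Hitchin \cite{Hi} and S.~Zhang \cite{Zh}. We give a characterization in every dimension, by measuring positivity against volume.

Recall that a holomorphic vector bundle $E$ is \emph{RC-positive} if it has a Hermitian metric such that, for every nonzero $a\in E_x$, there is $u\in T_xX$ with $R^E(u,\bar u,a,\bar a)>0$.

\begin{definition}
An ample $\Q$-line bundle $L$ on a projective manifold $X$ of dimension $n$ is \emph{admissible} if $T_X^{\ts n\ell}\ts L^{-(n+1)\ell}$ is RC-positive for every sufficiently divisible $\ell>0$.
\end{definition}

\noindent On a rationally connected manifold, a small multiple of any ample line bundle is admissible, by \cite[Theorem~1.7]{LZZ}. On $\P^n$, the bundle $\sO(t)$ is admissible for $0<t<1$, and the jet argument of Datar--Seshadri \cite{DS} shows that $L^n\le1$ always. Our first main result is

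\begin{theorem}\label{A}
Let $L$ be an admissible $\Q$-line bundle on a projective manifold $X$ of dimension $n$.
\begin{enumerate}
\item If $L^n>49/50$, then $X$ is rational.
\item If $L^n\ge v_0>0$, then $X$ is birational to a hypersurface of $\P^{n+1}$ whose degree is bounded in terms of $n$ and $v_0$.
\end{enumerate}
\end{theorem}

For a compact K\"ahler manifold $(X,\omega)$, let $\kappa(x)$ be the minimum of the holomorphic sectional curvature at $x$, and put
$$\bar\kappa(\omega)=\frac{\int_X\kappa\,\omega^n}{\int_X\omega^n},\qquad v(\omega)=\frac1{(2\pi)^n}\int_X\omega^n .$$
The Fubini--Study metric has $\bar\kappa=2$ and $v=1$. Any metric of positive holomorphic sectional curvature can be scaled so that $\bar\kappa=2$. The weaker hypothesis $\bar\kappa>0$ was proposed in \cite[Problem~5.10]{FWYY}. Our second main result is

\begin{theorem}\label{B}
Let $(X,\omega)$ be a compact K\"ahler manifold of dimension $n$ with $\bar\kappa(\omega)\ge2$.
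\begin{enumerate}
\item If $v(\omega)>99/100$, then $X$ is projective and rational.
\item If $v(\omega)\ge v_0>0$, then $X$ is birational to a hypersurface of $\P^{n+1}$ whose degree is bounded in terms of $n$ and $v_0$.
\end{enumerate}
\end{theorem}

\noindent Averaging makes the curvature condition flexible enough for a converse.

\begin{corollary}\label{C}
For a compact K\"ahler manifold $X$ of dimension $n$, the following are equivalent:
\begin{enumerate}
\item $X$ is projective and rational;
\item for every $c<1$, some smooth modification of $X$ has a K\"ahler metric with $\bar\kappa=2$ and $v>c$;
\item some smooth modification of $X$ has a K\"ahler metric with $\bar\kappa\ge2$ and $v>99/100$;
\item some smooth projective modification of $X$ has an admissible $L$ with $L^n>49/50$.
\end{enumerate}
\end{corollary}

\begin{remark}\label{sharp}
The constants do not depend on the dimension, but we do not claim that they are optimal. For every $n\ge64$, Theorem \ref{B}(1) is false with a constant less than $1/64$ (see Section \ref{hsc}). Modifications are needed in Corollary \ref{C}: on a quadric of dimension $n\ge3$, the total scalar curvature shows that $\bar\kappa\ge2$ forces $v\le2n^n/(n+1)^n\le27/32$.
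\end{remark}

\begin{remark}
Datar--Seshadri \cite{DS} proved that $v\le1$ when $\kappa\ge2$ everywhere, with equality only for $\P^n$. When $\Ric(\omega)\ge(n+1)\omega$, Li--Miao--Zhang \cite{LMZ} found the sharp volume above which $X\cong\P^n$. Such a biregular conclusion is impossible in Theorem \ref{B}, since every smooth projective modification of $\P^n$ satisfies the hypothesis of (1).
\end{remark}

Here is the idea of the rationality proof. Curvature bounds the average order of vanishing, at a general point $x$, of the sections of an ample line bundle. If the volume is large, their leading terms must then form almost complete linear systems on the exceptional divisor over $x$. If $X$ is irrational, the minimal model program forces these systems to have large fixed parts or non-canonical singularities. This costs a fraction of the sections which does not shrink as the dimension grows.

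Organization. Section \ref{pre} collects the results we quote. Section \ref{jets} passes from RC-positivity to slopes and jets. Sections \ref{rat} and \ref{bdd} prove the two parts of Theorem \ref{A}. Section \ref{hsc} proves Theorem \ref{B} and Corollary \ref{C}, and Section \ref{open} lists what remains open.

\section{Background materials}\label{pre}

\noindent\textbf{2.1. Curvature.} Manifolds are connected, and our conventions are those of \cite{Yang18}. For a K\"ahler metric, $H_\omega(u)=R(u,\bar u,u,\bar u)/|u|^4$. Its mean $\hat H_\omega$ over the directions at a point is $2s/(n(n+1))$, where $s=\tr_\omega\Ric(\omega)$. Let $d\nu=\omega^n/\int_X\omega^n$ and
$$\deg_\omega\mathcal F=2\pi n\,c_1(\mathcal F)\cdot[\omega]^{n-1}/[\omega]^n.$$
For a Hermitian line bundle this is $\int_X\tr_\omega R\,d\nu$. We use two facts on a compact K\"ahler manifold.

\begin{itemize}
\item[(C1)] If $\tr_\omega R^{(E,h)}>0$, then $E$ is RC-positive, and if moreover $E=T_X$, then $X$ is projective and rationally connected. If $E$ is RC-positive, then $H^0(X,E^*)=0$ \cite[Theorem~3.6, Corollary~1.5, Proposition~4.2]{Yang18}.
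\item[(C2)] The least Harder--Narasimhan slope of $E$ for $\deg_\omega$ is the supremum of the $t$ such that $\tr_\omega R^{(E,h)}\ge t$ for some $h$ \cite[Theorem~1.5]{LZZ}.
\end{itemize}

\noindent\textbf{2.2. Slopes.} A \emph{movable class} on a projective manifold $X$ is a linear form $\gamma$ on $N^1(X)_\R$ which is nonnegative on effective divisors. Harder--Narasimhan filtrations exist for $\gamma$, and reflexive tensor products of semistable sheaves are semistable \cite{GKP}. We write $\mu_1\le\dots\le\mu_n$ for the Harder--Narasimhan slopes of $T_X$, repeated according to rank. An invertible subsheaf of $\Omega_X^{\ts p}$ thus has degree at most $-p\mu_1$.

\medskip
\noindent\textbf{2.3. Birational geometry.} Varieties are projective and boundaries are effective $\Q$-divisors. A pair is $\eps$-lc if all its log discrepancies are at least $\eps$. The reduced exceptional divisor of a birational morphism $p$ is $\Ex(p)$. We often use one letter for a divisor and its pull-backs.

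\begin{itemize}
\item[(M1)] \cite{BCHM} Let $(V,\Delta)$ be $\Q$-factorial and klt. If $K_V+\Delta$ is not pseudo-effective, a minimal model program (MMP) ends with a Mori fibre space. Given $V\to T$, suppose that $K_V+\Delta$ is big over $T$, or that it is pseudo-effective and $\Delta$ is big. Then an MMP over $T$ ends with a model on which it is semiample over $T$. If $\Delta$ is big and the least $t$ with $K_V+t\Delta$ pseudo-effective lies in $(0,1]$, then this $t$ is rational.
\item[(M2)] \cite{Ka} Let $(V,\Delta)$ be klt of dimension $n$, with $K_V+\Delta$ nef over $T$. If $H$ is an ample Cartier divisor on $T$, then $K_V+\Delta+2nH$ is nef.
\item[(M3)] \cite[Theorem~1.2]{Bi19}, \cite[Theorems~1.1 and~1.8]{Bi21} Let $(F,\Delta)$ be $\eps$-lc of dimension at most $n$, with $K_F+\Delta\sim_\Q0$ and $-K_F$ nef and big. There are an integer $m_0>0$ and a rational $\eta\in(0,1)$, depending only on $n$ and $\eps$, such that $\vol(-K_F)\le m_0$, the system $|-m_0K_F|$ is birational, and $(F,\Delta+\eta G)$ is klt for every effective $G\sim_\Q-K_F$.
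\item[(M4)] Let $g:V\to S$ be a contraction with $K_V+\Delta\sim_\Q g^*D$ and klt general fibre. Then $D\sim_\Q K_S+B+M$, where the discriminant $B$ is effective and the moduli part $M$ is the trace of a nef b-divisor \cite{Am}. If $(V,\Delta)$ is $\eps$-lc and $-K_V$ is big over $S$, the coefficients of the discriminant on every birational model over $S$ are at most $1-\delta$, where $\delta=\delta(\dim V,\eps)\in(0,1/2]\cap\Q$ \cite[Theorem~1.1]{Bi23}.
\end{itemize}

\noindent The results (M2)--(M4) are used only for boundedness, in Section \ref{bdd}.

\section{RC-positivity, slopes and jets}\label{jets}

Both curvature hypotheses will be reduced to the following notion.

\begin{definition}
A \emph{positive triple} $(X,A,\gamma)$ consists of a projective manifold of dimension $n$, an ample $\Q$-divisor and a movable class, such that
$$A\cdot\gamma<n,\qquad\mu_1>0,\qquad\sum_{i=1}^n\frac1{\mu_i}\le n .$$
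Its \emph{volume} is $A^n/(n+1)^n$.
\end{definition}

\noindent In a positive triple $\mu_1\ge1/n$ and $-K_X\cdot\gamma=\sum\mu_i\ge n$. In particular, $K_X+A$ is not pseudo-effective.

\begin{proposition}\label{adm}
If $L$ is admissible, there are positive triples on $X$ with $\mu_1\ge1$ and volume arbitrarily close to $L^n$.
\end{proposition}

\begin{proof}
Consider the classes $c_1(\mathcal N)+p\frac{n+1}nL$, where $p\ge1$ and $\mathcal N\subset\Omega_X^{\ts p}$ is invertible. None of them is big. Otherwise a multiple would give a nonzero section of $\Omega_X^{\ts n\ell}\ts L^{(n+1)\ell}$ with $\ell$ as divisible as we like, contrary to (C1). These classes are closed under addition, so their convex hull misses the open cone of big classes. By separation, some movable class $\gamma\ne0$ is nonpositive on all of them. Scale it so that $(n+1)L\cdot\gamma=n$.

If $\mathcal Q$ is a torsion-free quotient of $T_X$ of rank $p$, then $(\det\mathcal Q)^{-1}\subset\Omega_X^{\ts p}$, so $c_1(\mathcal Q)\cdot\gamma\ge p$. Hence $\mu_1\ge1$. Take $A=t(n+1)L$ with $t<1$ rational and close to $1$.
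\end{proof}

Suppose $kA$ is Cartier. Put $U=H^0(X,kA)$ and $N=\dim U$. For a point $x$, let $U_j\subset U$ consist of the sections vanishing to order at least $j$ at $x$. Set
$$r_j=\dim U_j/U_{j+1},\qquad v_k=\frac{n!\,N}{k^n(n+1)^n}.$$
Then $v_k$ tends to the volume of the triple. The next lemma is the jet argument of Datar--Seshadri \cite{DS} and Lyu--Zhang \cite{LZ}, with the individual slopes retained as in Bie--Yu \cite{BY}. We also need to record the average order of vanishing.

\begin{lemma}\label{jet}
Let $(X,A,\gamma)$ be a positive triple. For $k$ large and divisible and $x$ general, there are $a_1,\dots,a_n>0$ such that
\begin{equation}\label{three}
\sum_i\mu_ia_i\le n,\qquad\frac1{kN}\sum_jjr_j\le\sum_ia_i,\qquad v_k\le\prod_ia_i .
\end{equation}
Consequently, with $\psi(t)=t-1-\log t\ge0$,
\begin{equation}\label{psi}
\sum_i\bigl(\psi(1/\mu_i)+\psi(\mu_ia_i)\bigr)\le-\log v_k .
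\end{equation}
\end{lemma}

\begin{proof}
Filter $U\ts\sO_X$ by the kernels of its maps to the jet bundles of $kA$. This filtration is finite. Its graded pieces $\mathcal G_j$ have rank $r_j$ and embed in $\Sym^j\Omega_X\ts\sO(kA)$.

Outside codimension two, the Harder--Narasimhan filtration of $T_X$ induces a filtration of $\Sym^j\Omega_X$ with semistable pieces. Their slopes, repeated according to rank, are the numbers $-\sum\mu_i\alpha_i$ with $\alpha\in\mathbb N^n$ and $|\alpha|=j$. Intersecting this filtration with $\mathcal G_j$, we find a set $\Gamma_j$ of $r_j$ distinct such $\alpha$ with
$$c_1(\mathcal G_j)\cdot\gamma\le\sum_{\alpha\in\Gamma_j}\Bigl(kA\cdot\gamma-\sum_i\mu_i\alpha_i\Bigr).$$
The left sides add up to zero.

Let $\Sigma$ be the union of the cubes $k^{-1}(\alpha+[0,1)^n)$ for $\alpha\in\bigcup\Gamma_j$, and let $(a_i)$ be its barycentre. Then $\sum\mu_ia_i\le A\cdot\gamma+\sum\mu_i/(2k)$, which gives the first inequality for large $k$. The second is immediate. For the third,
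$$\frac N{k^n}=\int_\Sigma\Bigl(n+1-\sum\frac{u_i}{a_i}\Bigr)du\le\int_{\R^n_{\ge0}}\Bigl(n+1-\sum\frac{u_i}{a_i}\Bigr)_+du=\frac{(n+1)^n}{n!}\prod a_i .$$
Finally, (\ref{psi}) follows from (\ref{three}) and $\sum1/\mu_i\le n$.
\end{proof}

\section{RC-positivity and rationality}\label{rat}

In this section we prove Theorem \ref{A}(1). Applying Mori theory to the blow-up of a smooth point is an idea that we take from Liu--Zhuang \cite{LiZh}, who characterize $\P^n$ by Seshadri constants. The first lemma is a standard kind of MMP argument.

\begin{lemma}\label{mmp}
Let $Y$ be a projective manifold of dimension $n\ge2$, let $E\subset Y$ be a smooth prime divisor, and let $P$ be a nef $\Q$-divisor. If $K_E+P|_E$ is pseudo-effective and $K_Y+E+P$ is not, then $Y$ is birational to $E\times\P^1$.
\end{lemma}

\begin{proof}
Adding a small ample divisor, we may assume that $P$ is ample. Then $E+P$ is $\Q$-linearly equivalent to a klt boundary, so a $(K_Y+E+P)$-MMP ends with a Mori fibre space. Let $Y'\to Z$ be one of its extremal contractions, and suppose that $E$ has a strict transform $E'$ on $Y'$. We claim that $E'\to Z$ is generically finite onto its image.

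If not, take a general complete intersection curve $\Gamma$ in a component of a general fibre of the normalization of $E'$ over its image. Let $\hat Y$ be a common resolution of $Y$ and $Y'$ on which the strict transform $\hat E$ of $E$ is smooth. The curve $\Gamma$ avoids any given subset of codimension two. It therefore lies in the open set where the normalization agrees with $\hat E$, and it moves in a family covering $\hat E$. Since the different is effective,
$$(K_{Y'}+E')\cdot\Gamma\ge K_{\hat E}\cdot\Gamma\ge K_E\cdot\Gamma .$$
Let $P'$ be the push-forward of $P$. By the negativity lemma, $P'-P$ is effective on $\hat Y$ and exceptional over $Y'$. Hence $P'\cdot\Gamma\ge P\cdot\Gamma$. Thus $(K_{Y'}+E'+P')\cdot\Gamma\ge(K_E+P|_E)\cdot\Gamma\ge0$, a contradiction.

It follows that $E$ is never contracted, and that the final Mori fibre space has a base $Z$ of dimension $n-1$ dominated by $E'$. A general fibre $F$ satisfies $0<E'\cdot F<-K_{Y'}\cdot F\le2$. So $F\cong\P^1$ and $E'$ is a rational section.
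\end{proof}

\begin{lemma}\label{convex}
Let $\alpha$ be uniformly distributed on $\{\alpha\in\R^n_{\ge0}:\sum\alpha_i=n\}$. Let $2\le c\le n-1$, and let $w_1,\dots,w_c\ge0$ have sum $1$. Then
$$\Pr\Bigl(\sum_{i\le c}w_i\alpha_i\le1-\frac1c\Bigr)\ge\frac1{10}.$$
\end{lemma}

\begin{proof}
The density of $(\alpha_1,\dots,\alpha_c)$ on $\R^c_{\ge0}$ is a nonincreasing function of $\alpha_1+\dots+\alpha_c$. By scaling, the probability is at least $(1-1/c)^c\Pr(\sum w_i\alpha_i\le1)$. The last factor is at least $1/e$, by Gr\"unbaum's theorem on half-spaces through the barycentre of a convex body \cite{Gr}. For $c\ge3$ we obtain at least $8/(27e)>1/10$.

For $c=2$, the half-plane in question is bounded by a line through $(1/2,1/2)$. Let $f(t)$ be the fraction of the segment $\{\alpha_1+\alpha_2=1-t\}\cap[0,1]^2$ which it contains. For $0<t<1$ we have $f(t)+f(-t)=1$ and $f(t)\ge1/2$. Since the density is monotone, the probability is at least
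$$\tfrac12\Pr(\alpha_1,\alpha_2\le1)=\tfrac12\Bigl(1-2\bigl(1-\tfrac1n\bigr)^{n-1}+\bigl(1-\tfrac2n\bigr)^{n-1}\Bigr)\ge\tfrac12\bigl(1-\tfrac89+\tfrac19\bigr)=\tfrac19.\qedhere$$
\end{proof}

The following estimate is the key step. It uses a Noether--Fano type inequality, followed by a degeneration to monomials in the manner of \cite{dFEM}.

\begin{proposition}\label{loss}
Let $X$ be an irrational projective manifold of dimension $n=m+1\ge3$. Let $A$ be an ample $\Q$-divisor such that $K_X+A$ is not pseudo-effective. Then, at any point and for $0\le j\le(n+1)k$,
$$m!\,r_j\le\max\Bigl\{(nk)^m,\ \tfrac9{10}j^m\Bigr\}+O(k^{m-1}),$$
where the implied constant depends only on $n$.
\end{proposition}

\begin{proof}
Assume $r_j>0$. Taking leading terms identifies $U_j/U_{j+1}$ with a space of forms of degree $j$ on the exceptional divisor $\P^m$ over $x$. Dividing by their greatest common factor gives a space $\mathcal W$ of forms of degree $d\le j$, of dimension $r_j$ and without fixed component. If $d<nk$, we are done. Assume $d\ge nk$.

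Blow up $x$ and then resolve the base ideal of $U_j$. We obtain a manifold $Y$ on which the moving part $M$ of $U_j$ is free and the strict transform $E$ of $\P^m$ is smooth. Put $P=M/k$. The push-forward of $K_Y+E+P$ to $X$ is $K_X+A$ minus an effective divisor, so $K_Y+E+P$ is not pseudo-effective. As $E$ is rational and $X$ is not, Lemma \ref{mmp} shows that $K_E+P|_E$ is not pseudo-effective. Neither is $K_E+\frac ndM|_E$, because $n/d\le1/k$.

The divisor $M|_E$ is the moving part of the pull-back of $\mathcal W$. Write
$$M|_E\sim\sO(d)-\sum m_iF_i,\qquad K_E\sim\sO(-n)+\sum b_iF_i,$$
where the $F_i$ are exceptional over $\P^m$. Then $\frac ndm_i>b_i$ for some $i$. Let $Z\subset\P^m$ be the centre of this $F_i$. Its codimension $c$ satisfies $2\le c\le m$ and $b_i\ge c-1$. At every point of $Z$, the log canonical threshold of the base ideal of $\mathcal W$ is therefore at most
$$\frac{b_i+1}{m_i}<\lambda:=\frac nd\cdot\frac c{c-1}.$$

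Choose homogeneous coordinates $(y_1,\dots,y_c,z_{c+1},\dots,z_n)$ such that $Z$ misses $\{z=0\}$. Then $Z$ projects onto $\Lambda=\{y=0\}$. So every point of $\Lambda$ is a limit, as $t\to0$, of points of the images of $Z$ under $(y,z)\mapsto(ty,z)$. Transport $\mathcal W$ by these automorphisms and take the limit in the Grassmannian. Then take a second limit under a generic one-parameter group of diagonal matrices, which preserves $\Lambda$. The result is spanned by $r_j$ monomials. By semicontinuity of thresholds \cite[\S9.5.D]{La}, its base ideal has threshold at most $\lambda$ at every point of $\Lambda$.

Near a general point of $\Lambda$ this ideal is generated by monomials in $y$. By Howald's formula \cite[Theorem~9.3.27]{La}, the point $\lambda^{-1}(1,\dots,1)\in\R^c$ is not interior to its Newton polyhedron. Hence there are $w_i\ge0$ with sum $1$ such that the exponents $\alpha$ of all $r_j$ monomials satisfy
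$$\sum_{i\le c}w_i\alpha_i\ge\frac dn\Bigl(1-\frac1c\Bigr).$$
By Lemma \ref{convex}, this cuts out a convex part of the simplex $|\alpha|=d$ of relative volume at most $9/10$. It contains at most $\frac9{10}d^m/m!+O(d^{m-1})$ lattice points, uniformly in $w$.
\end{proof}

\begin{theorem}\label{gap}
Let $(X,A,\gamma)$ be a positive triple. If its volume exceeds $99/100$, or if $\mu_1\ge1$ and its volume exceeds $49/50$, then $X$ is rational.
\end{theorem}

\begin{proof}
Since $\mu_1>0$, no $\Omega_X^{\ts p}$ with $p\ge1$ has a nonzero section. This settles the case $n\le2$, by Castelnuovo's criterion. Suppose that $n=m+1\ge3$ and that $X$ is irrational. By (\ref{three}),
\begin{equation}\label{sum}
v_k\Bigl(n+1-\sum a_i\Bigr)\le\frac{n!}{k^n(n+1)^n}\sum_{j\le(n+1)k}\Bigl(n+1-\frac jk\Bigr)r_j .
\end{equation}
For $j\le nk$ use $r_j\le\binom{j+m}m$, and for $j>nk$ use Proposition \ref{loss}. Since $\frac n{(n+1)^n}\int_0^{n+1}(n+1-t)t^mdt=1$, the right side of (\ref{sum}) is at most $1-I_1+I_2+o(1)$, where
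\begin{align*}
I_1&=\frac n{(n+1)^n}\int_n^{n+1}(n+1-t)\frac{t^m}{10}\,dt=\frac1{10}\Bigl(1-\frac{2n+1}{n+1}\Bigl(\frac n{n+1}\Bigr)^n\Bigr),\\
I_2&=\frac n{(n+1)^n}\int_n^{n+1}\Bigl(n^m-\frac9{10}t^m\Bigr)_+dt .
\end{align*}
From $(1+1/n)^{n+1/2}\ge e$ and $n\ge3$ we get $I_1\ge\frac1{10}\bigl(1-\frac7{e\sqrt{12}}\bigr)>0.0256$. From $(n+s)^m\ge n^m(1+2s/3)$ we get $I_2\le\frac1{120}\bigl(\frac n{n+1}\bigr)^n<0.0036$. Hence, for large $k$,
\begin{equation}\label{978}
v_k\Bigl(n+1-\sum a_i\Bigr)<0.978 .
\end{equation}
If $\mu_1\ge1$, then $\sum a_i\le n$, so the volume is at most $0.978<49/50$.

In general, suppose that $v_k>0.99$. Put $x_i=1/\mu_i$ and $y_i=\mu_ia_i$. The right side of (\ref{psi}) is less than $0.0101<\psi(1.15)$, so all $x_i,y_i\le1.15$. On $(0,1.15]$ we have $\frac12(t-1)^2\le1.15\,\psi(t)$. Since $\sum x_i\le n$ and $\sum y_i\le n$,
$$\sum a_i-n\le\sum(x_i-1)(y_i-1)\le1.15\sum\bigl(\psi(x_i)+\psi(y_i)\bigr)<0.012 .$$
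The left side of (\ref{978}) then exceeds $0.99\cdot0.988>0.978$, a contradiction.
\end{proof}

\noindent\emph{The proof of Theorem \ref{A}(1).} Combine Proposition \ref{adm} and Theorem \ref{gap}.\qed

\section{RC-positivity and birational boundedness}\label{bdd}

In this section we prove Theorem \ref{A}(2). The denominators of $L$ are not bounded, so we cannot use a fixed multiple of $L$ to embed $X$. Instead we build an integral divisor along a tower of Fano type fibrations. The volume estimate in the next lemma follows Jiang \cite{Ji}.

We shall use that, for a free divisor $H$ defining a birational morphism on a normal variety of dimension $d\ge1$, the genus of a general curve section gives
\begin{equation}\label{genus}
-2-(d-1)H^d\le K\cdot H^{d-1}\le(H^d)^2 .
\end{equation}

\begin{lemma}\label{fib}
Let $(V,\Delta)$ be a $\Q$-factorial $\eps$-lc pair of dimension $n$. Let $g:V\to S$ be a contraction with $d=\dim S<n$, such that $K_V+\Delta\sim_\Q g^*D$ and $-K_V$ is nef and big over $S$. If $d>0$, let $H$ be a free divisor on $S$ defining a birational morphism, with $H^d\le C$ and $CH-D$ pseudo-effective. Then there is an integral divisor $N$ on $V$ such that $|N|$ is birational and $\vol(K_V+\Delta+(2n+1)N)$ is bounded in terms of $n,\eps,C$.
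\end{lemma}

\begin{proof}
Let $m_0$ and $\eta$ be given by (M3) for the general fibre $F$. If $d=0$, take $N=-m_0K_V$. Assume $d>0$.

We first bound $\vol(-K_V+bH)$ in terms of $b,n,\eps$ and upper bounds for $H^d$ and $D\cdot H^{d-1}$. Suppose that $0\le G\sim_\Q-K_V-sH$. The boundary $(1-\eta)\Delta+\eta G$ is klt on $F$, and its adjoint divisor is the pull-back of $(1-\eta)D-\eta sH$. By (M4),
$$((1-\eta)D-\eta sH)\cdot H^{d-1}\ge K_S\cdot H^{d-1}.$$
So $s<s_0$ for a bounded $s_0>0$, by (\ref{genus}). For a general $V'\in|g^*H|$, the restriction sequences now give
$$\vol(-K_V+bH)\le n(b+s_0)\vol\bigl(-K_{V'}+(b+1)H\bigr).$$
If $d=1$, then $V'$ is a union of $\deg H$ general fibres, and (M3) applies. If $d>1$, repeat the argument on $(V',\Delta|_{V'})$ with $D+H$ in place of $D$. This does not require $\Q$-factoriality, and it proves the bound.

Next we construct $N$. Let $S\to S_0$ be the Stein factorization of the morphism given by $|H|$, and let $\pi:W\to V$ be a log resolution. For a small $\eps'>0$, let $\Theta$ be the part of $(1+\eta)\pi^{-1}_*\Delta+(1-\eps')\Ex(\pi)$ which dominates $S$. By (M3), $(W,\Theta)$ is klt, and on the general fibre $K_W+\Theta$ is $-\eta\pi^*K_F$ plus an effective exceptional divisor. Take a minimal model $(W',\Theta')$ over $S_0$ and put
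$$P=K_{W'}+\Theta'+(2n+1)H .$$
Work on a common resolution $\hat W$ of $W$ and $W'$. By (M2), $P-H$ is nef, and $P$ restricts to $-\eta K_F$ on the general fibre. Let $\Gamma$ be a curve through a very general point $x$. If $\Gamma$ is not in a fibre, then $P\cdot\Gamma\ge H\cdot\Gamma\ge\operatorname{mult}_x\Gamma$. If it is, then $P\cdot\Gamma\ge(\eta/m_0)\operatorname{mult}_x\Gamma$, since $|-m_0K_F|$ is birational. Thus the Seshadri constant of $P$ at $x$ is at least $\eta/m_0$.

The push-forward of $P$ to $V$ is at most
$$K_V+(1+\eta)\Delta+(2n+1)H\sim_\Q-\eta K_V+(1+\eta)D+(2n+1)H .$$
Put $G=-K_V+bH$, where $b$ is a sufficiently large bounded integer. By the negativity lemma, $\eta G-P$ is $\Q$-effective on $\hat W$. For $l=(2n+1)m_0$, the divisor $lG$ is therefore equivalent to an effective divisor plus a nef divisor with Seshadri constant greater than $2n$ at very general points. By Nadel vanishing, $|K_{\hat W}+\lceil lG\rceil|$ separates two very general points. Take $N=K_V+lG$. The required volume bound follows from the first part.
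\end{proof}

Fix a rational $\eps\in(0,1/2]$. Call $(X,\Delta)$ an \emph{$\eps$-pair} if $X$ is smooth, $\Delta$ is big with simple normal crossing support and coefficients at most $1-\eps$, and $K_X+\Delta$ is pseudo-effective. For a log resolution $p:Y\to X$ we put
$$\Delta_Y=p_*^{-1}\Delta+(1-\eps)\Ex(p).$$
Then $(Y,\Delta_Y)$ is an $\eps$-pair, and $K_Y+\Delta_Y-p^*(K_X+\Delta)$ is effective and exceptional.

\begin{proposition}\label{tower}
Let $(X,\Delta)$ be an $\eps$-pair of dimension $n\ge1$. Let $\gamma$ be a movable class with $\mu_1\ge1$ and $(K_X+\Delta)\cdot\gamma\le C$. Then there are a resolution $p:W\to X$ and a free divisor $H_W$ on $W$, defining a birational morphism, such that
$$\bigl(H_W+p^*\Delta+\Ex(p)\bigr)\cdot H_W^{n-1}$$
is bounded in terms of $n,\eps,C$.
\end{proposition}

\begin{proof}
The displayed number is unchanged on higher resolutions. We use induction on $n$.

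\emph{Step 1: a fibration.} Let $\tau\le1$ be the least number such that $K_X+\tau\Delta$ is pseudo-effective. Intersecting with $\gamma$ gives $\tau C\ge(1-\tau)n$. So $\tau$ is bounded away from zero, and we may replace $\Delta$ by $\tau\Delta$. By (M1), $K_X+\Delta$ now has an Iitaka fibration onto a base of dimension $d<n$. By flattening, we can represent it by a morphism $Y\to T$, with $Y\to X$ a log resolution and $T$ smooth, such that every divisor whose image in $T$ has codimension at least two is exceptional over $X$.

An MMP for $(Y,\Delta_Y)$ over $T$ gives $Y\dashrightarrow V_1\to S_1\to T$. Here $S_1\to T$ is birational, and $K_{V_1}+\Delta_{V_1}$ is the pull-back of a $\Q$-effective divisor $D_1$ on $S_1$. If $d=0$, put $Y'=Y$, $V=V_1$, $S=S_1$ and go to Step 4.

\emph{Step 2: induction on the base.} Write $D_1\sim_\Q K_{S_1}+B+M$ as in (M4). Let $\sigma:Z\to S_1$ be a log resolution on which the moduli b-divisor descends to a nef divisor $M_Z$. Put
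$$\Delta_Z=\sigma_*^{-1}B+(1-\delta)\Ex(\sigma)+\Theta,$$
where $\Theta$ is a general divisor with small coefficients, $\Q$-linearly equivalent to $M_Z$ plus a small ample divisor. Then $K_Z+\Delta_Z$ is the sum of $\sigma^*D_1$, an effective exceptional divisor and that small ample divisor. So $(Z,\Delta_Z)$ is a $\delta$-pair.

Define a movable class $\gamma_Z$ as follows: pull a divisor back to a resolution of $X\dashrightarrow Z$, push it forward to $X$, and intersect with $\gamma$. By the choice of $T$, this class vanishes on $\sigma$-exceptional divisors. Also $D_1\cdot\gamma_Z\le(K_X+\Delta)\cdot\gamma$. Hence we may assume that $(K_Z+\Delta_Z)\cdot\gamma_Z\le C+1$. An invertible subsheaf of $\Omega_Z^{\ts r}$ induces one of $\Omega_X^{\ts r}$ of the same degree, so the least slope of $T_Z$ is at least $1$. By induction there are $q:Z'\to Z$ and a free divisor $H$, defining a birational morphism, such that
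\begin{equation}\label{ind}
\bigl(H+q^*\Delta_Z+\Ex(q)\bigr)\cdot H^{d-1}\quad\text{is bounded.}
\end{equation}

\emph{Step 3: a model over the new base.} Let $Z'\to S_0$ be the Stein factorization of the morphism given by $|H|$. Let $Y'\to Y$ be a log resolution mapping to $Z'$. An MMP for $(Y',\Delta_{Y'})$ over $S_0$ gives $Y'\dashrightarrow V\to S\to S_0$, where $S\to S_0$ is birational and $K_V+\Delta_V$ is the pull-back of a divisor $D$ on $S$. Replace $Z'$ by a higher model dominating $S$.

The generic fibres of $(V,\Delta_V)$ and $(V_1,\Delta_{V_1})$ are crepant birational. On a common resolution over $Z'$, the crepant pull-back of $\Delta_V$ minus that of $\Delta_{V_1}$ is therefore the pull-back of a divisor $R\sim_\Q D-D_1$ on $Z'$. So the two moduli parts agree, and the discriminants differ by $R$.

A prime divisor of $S_1$ is dominated by a prime divisor of $V_1$. The latter has the same coefficient in $\Delta_{V_1}$ as in $\Delta_{Y'}$. Since the MMP for $Y'$ does not decrease discrepancies, $R\le0$ along every prime divisor of $S_1$. Along all other prime divisors of $Z'$, the discriminant of $(V,\Delta_V)$ has coefficient at most $1$. As $\delta\le1/2$, we obtain
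$$D\cdot H^{d-1}\le\bigl(K_{Z'}+2q^*\Delta_Z+\Ex(q)\bigr)\cdot H^{d-1}.$$
This is bounded, by (\ref{genus}) and (\ref{ind}). By (M2), $D+2nH$ is nef. Siu's criterion \cite[Theorem~2.2.15]{La} says that a difference $G_1-G_2$ of nef divisors is big if $G_1^d>d\,G_1^{d-1}\cdot G_2$. It shows that $C'H-D$ is big for a bounded $C'$.

\emph{Step 4: conclusion.} Run an MMP over $S$ for $K_V+(1+t)\Delta_V$, with $t>0$ small. It is crepant for $(V,\Delta_V)$ and makes $-K_V$ nef and big over $S$. Let $N$ be given by Lemma \ref{fib}. Take a log resolution $p:W\to X$, dominating $Y'$ and $V$, on which the moving part $H_W$ of $|N|$ is free. Pushing forward to $V$ shows that $\vol(K_W+\Delta_W+(2n+1)H_W)$ is bounded.

Take a minimal model of $(W,\Delta_W)$ over the normalized image of $|H_W|$. On it the divisor $P=K+\Delta+2nH_W$ is nef, by (M2), and the last volume equals $(P+H_W)^n$. This bounds $H_W^n$ and $P\cdot H_W^{n-1}$. Hence $(K_W+\Delta_W)\cdot H_W^{n-1}$ is bounded. By (\ref{genus}), so are the $H_W$-degrees of $p_*^{-1}\Delta$ and $\Ex(p)$. Finally, write
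$$K_W+p_*^{-1}\Delta+\Ex(p)=p^*(K_X+\Delta)+\sum a_EE,$$
where $E$ runs over the exceptional divisors. Since $K_X+\Delta$ is pseudo-effective, $\sum a_EE$ has bounded degree. Since $(X,\Delta/(1-\eps))$ is log canonical, $\operatorname{ord}_E\Delta\le a_E/\eps$. So $p^*\Delta$ has bounded degree too.
\end{proof}

\begin{theorem}\label{bounded}
If $(X,A,\gamma)$ is a positive triple of dimension $n$ and volume at least $v_0>0$, then $X$ is birational to a hypersurface of degree bounded in terms of $n$ and $v_0$.
\end{theorem}

\begin{proof}
Suppose that $K_X+tA$ is not pseudo-effective, where $t>0$. Then it is negative on a covering family of curves \cite{BDPP}. By bend and break \cite{MM}, $X$ is covered by rational curves of $A$-degree at most $2n/t$. Thus there is a generically \'etale map $\P^1\times T\to X$ whose curves have such a degree, and a general $x\in X$ is the image of a point where it is \'etale. Expanding sections along $T$ gives
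$$\dim U/U_j\le\binom{j+n-2}{n-1}\Bigl(\frac{2nk}t+1\Bigr).$$
By (\ref{three}), $\sum jr_j\le kNn/\mu_1\le kNn^2$. Hence $\dim U/U_j\ge N/2$ for $j=2n^2k$. Letting $k\to\infty$, we get $A^n\le2(2n^2)^n/t$.

So $K_X+tA$ is pseudo-effective for an integer $t=t(n,v_0)$. Choose a smooth $\Delta\sim_\Q tA$ with coefficients at most $1/2$, and apply Proposition \ref{tower} with the class $n\gamma$. It gives a birational image of $X$ of bounded degree. A general projection makes this image a hypersurface.
\end{proof}

\noindent\emph{The proof of Theorem \ref{A}(2).} Combine Proposition \ref{adm} and Theorem \ref{bounded}.\qed

\section{Holomorphic sectional curvature and rationality}\label{hsc}

\noindent\textbf{6.1. From curvature to slopes.} We combine the Weitzenb\"ock formula for $(1,1)$-forms with Royden's averaging argument, which is also used in \cite{DS}. Integration by parts was applied to quotients of $T_X$ by Heier--Wong \cite{HW}.

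\begin{lemma}\label{slopes}
Let $(X,\omega)$ be a compact K\"ahler manifold with $\bar\kappa\ge2$. The Harder--Narasimhan slopes $\lambda_1\le\dots\le\lambda_n$ of $T_X$ for $\deg_\omega$ are positive, and $\sum1/\lambda_i\le n/(n+1)$.
\end{lemma}

\begin{proof}
Let $\tau$ be a Hermitian endomorphism of $T_X$, with eigenvalues $t_i$ in a unitary eigenframe. Put $R(\tau,\tau)=\sum R_{i\bar ik\bar k}t_it_k$. For smooth $\tau$, integrating by parts twice and commuting derivatives gives
$$\int_X\sum_{i,j,k}\nabla_k\tau_{i\bar j}\overline{\nabla_i\tau_{k\bar j}}\,d\nu=\int_X\Bigl(\sum_j\Bigl|\sum_i\nabla_{\bar i}\tau_{i\bar j}\Bigr|^2-\tr(\Ric\tau^2)+R(\tau,\tau)\Bigr)d\nu .$$
With $\nabla'$ the $(1,0)$-part of the connection, it follows that
\begin{equation}\label{weitz}
\int_XR(\tau,\tau)\,d\nu\le\int_X\bigl(\tr(\Ric\tau^2)+|\nabla'\tau|^2\bigr)d\nu .
\end{equation}
By density, (\ref{weitz}) holds for all $\tau\in W^{1,2}$.

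Let $T_X=\mathcal F_0\supset\dots\supset\mathcal F_l=0$ be the Harder--Narasimhan filtration. The orthogonal projection $q_a$ onto $\mathcal F_a^\perp$ lies in $W^{1,2}$, and the Chern--Weil formula \cite{UY} reads
$$\deg_\omega(T_X/\mathcal F_a)=\int_X\bigl(\tr(\Ric q_a)+|\nabla'q_a|^2\bigr)d\nu .$$
Let $E_a$ be the image of $q_a-q_{a-1}$. Since $\nabla'$ preserves each $\mathcal F_a^\perp$, its only off-diagonal blocks are maps $\beta_{ab}:E_b\to E_a$ with $a<b$. Take $\tau=\sum s_a(q_a-q_{a-1})$ with constants $s_1\ge\dots\ge s_l\ge0$, and list its eigenvalues as $t_1\ge\dots\ge t_n$. Then $|\nabla'\tau|^2=\sum_{a<b}(s_a-s_b)^2|\beta_{ab}|^2$, while the Chern--Weil formula gives
$$\sum\lambda_it_i^2=\int_X\Bigl(\tr(\Ric\tau^2)+\sum_{a<b}(s_a^2-s_b^2)|\beta_{ab}|^2\Bigr)d\nu .$$
As $s_a^2-s_b^2\ge(s_a-s_b)^2$, this is at least $\int_XR(\tau,\tau)\,d\nu$.

Average the inequality $R(u,\bar u,u,\bar u)\ge\kappa|u|^4$ over a complex Gaussian vector $u$ of covariance $\tau$. This gives $2R(\tau,\tau)\ge\kappa\,((\sum t_i)^2+\sum t_i^2)$. The $t_i$ are constant, so
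$$\sum\lambda_it_i^2\ge\Bigl(\sum t_i\Bigr)^2+\sum t_i^2\ge\frac{n+1}n\Bigl(\sum t_i\Bigr)^2 .$$
Taking $\tau=q_1$ shows that $\lambda_1>0$. Now take $t_i=1/\lambda_i$.
\end{proof}

\noindent\emph{The proof of Theorem \ref{B}.} By Lemma \ref{slopes}, (C2) and (C1), $X$ is projective and rationally connected. So $h^{2,0}(X)=0$, and $L=[\omega]/2\pi$ is an ample real class with $L^n=v(\omega)$. For $\gamma=\frac n{n+1}L^{n-1}/L^n$ we have $\mu_i=\lambda_i/(n+1)$ and $(n+1)L\cdot\gamma=n$. Approximate $(n+1)L$ by ample $\Q$-divisors $A$ with $A\cdot\gamma<n$. This gives positive triples whose volumes tend to $v(\omega)$. Apply Theorems \ref{gap} and \ref{bounded}.\qed

\medskip
\noindent\textbf{6.2. Construction of metrics.} The converse and the irrational examples come from one construction.

\begin{proposition}\label{metric}
Let $G\subset U(n+1)$ be a finite group, possibly trivial, such that the fixed locus in $\P^n$ of each $g\ne1$ has codimension at least two. Let $Y$ be a projective manifold with a birational morphism $\pi:Y\to\P^n/G$. Then $Y$ has K\"ahler metrics $\omega_k$ with $\bar\kappa(\omega_k)\to2$ and $v(\omega_k)\to1/|G|$.
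\end{proposition}

\begin{proof}
Let $k$ be a multiple of $|G|$. The invariant forms of degree $k$ have no common zero. An orthonormal basis of them defines a morphism from $Y$ to a projective space. Let $\theta_k$ be the pull-back of $k^{-1}\omega_{FS}$. Then $\int_Y\theta_k^n=(2\pi)^n/|G|$, and the corresponding form on $\P^n$ is
$$\omega_{FS}+\frac{\sqrt{-1}}k\partial\bar\partial\log\sum_{g\in G}\phi_g^k,\qquad\phi_g(z)=\frac{\langle gz,z\rangle}{|z|^2}.$$
We have $|\phi_g(z)|\le1-c\operatorname{dist}(z,\operatorname{Fix}g)^2$ for some $c>0$. Outside the $k^{-1/3}$-neighbourhood of the fixed loci of the $g\ne1$, this form therefore tends to $\omega_{FS}$ in $C^2$, faster than any power of $1/k$. That neighbourhood has volume $O(k^{-4/3})$. Hence there is a compact set $Q_k\subset Y$ on which $\theta_k$ is K\"ahler with $H_{\theta_k}=2+o(1)$, and whose complement has $\theta_k$-volume $O(k^{-4/3})$.

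Fix a K\"ahler form $\chi$ on $Y$ and put $\omega=\theta_k+\eps\chi$. In all limits below, $\eps\to0$ first and then $k\to\infty$. The Gauss equation for the graph of the morphism gives
$$H_\omega\le b:=2k+C\eps(\tr_\omega\chi)^2,$$
where $C>0$ depends only on $\chi$. The function $\eps\tr_\omega\chi$ is at most $n$ and tends to zero almost everywhere. So
$$\int_Y\eps(\tr_\omega\chi)^2\omega^n=n\int_Y(\eps\tr_\omega\chi)\,\chi\wedge\omega^{n-1}\longrightarrow0,$$
and consequently $\int_{Y\setminus Q_k}b\,\omega^n\to0$.

The map $\P^n\to\P^n/G$ is \'etale in codimension one, and $\pi$-exceptional divisors have $\theta_k$-degree zero. Thus
$$\int_Y\hat H_\omega\,\omega^n=\frac{4\pi}{n+1}c_1(Y)\cdot[\omega]^{n-1}\longrightarrow\frac{2(2\pi)^n}{|G|}.$$
The integrals of $\hat H_\omega$ and of $\kappa$ over $Q_k$ have this same limit. Hence $\int_{Y\setminus Q_k}\hat H_\omega\,\omega^n\to0$.

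On each unit sphere, $b-H_\omega$ is a nonnegative polynomial of degree four. Its maximum is at most a dimensional constant times its mean, so $0\le b-\kappa\le C_n(b-\hat H_\omega)$. Therefore $\int_{Y\setminus Q_k}\kappa\,\omega^n\to0$. Choosing $\eps=\eps(k)$ small enough proves the proposition.
\end{proof}

\noindent\emph{The proof of Corollary \ref{C}.} If $X$ is rational, some projective manifold $Y$ has birational morphisms to both $X$ and $\P^n$. Proposition \ref{metric} with $G$ trivial gives (2) after rescaling, and (2) implies (3).

For these metrics on $Y$, inequality (\ref{psi}) gives $\psi((n+1)/\lambda_1)\le-\log v(\omega)$. So $\lambda_1\to n+1$ as $v(\omega)\to1$. We can therefore choose an ample $\Q$-line bundle $L$ near a multiple of $[\omega]$, with $L^n>49/50$ and $(n+1)\deg_\omega L<n\lambda_1$. Give $L$ a metric of constant mean curvature, and give $T_Y$ a metric from (C2). Then all the bundles $T_Y^{\ts n\ell}\ts L^{-(n+1)\ell}$ have positive mean curvature, so $L$ is admissible. Thus (1) implies (4).

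Conversely, (3) or (4) makes $X$ bimeromorphic to $\P^n$, by Theorem \ref{B} or Theorem \ref{A}. Being K\"ahler and Moishezon, $X$ is projective.\qed

\medskip
We can now justify the number $1/64$ in Remark \ref{sharp}. There is a group $G$ of order $64$ such that $W/G$ has nonzero unramified Brauer group, and so is irrational, for every faithful representation $W$ \cite{CHKK}. For $n\ge64$, let $W$ be the regular representation plus $n-64$ trivial ones. The fixed loci in $\P(W\oplus\C)$ have codimension at least $32$. By Proposition \ref{metric}, any projective resolution of $\P(W\oplus\C)/G$ has K\"ahler metrics with $\bar\kappa=2$ and $v$ arbitrarily close to $1/64$.

\section{Further questions}\label{open}

We have not found the optimal constants. For $n\ge64$, the best constant in Theorem \ref{B}(1) lies between $1/64$ and $99/100$.

\begin{question}
Do Theorems \ref{A}(1) and \ref{B}(1) hold with the constant $1/2$?
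\end{question}

\noindent Our results also leave open Yau's question whether positive holomorphic sectional curvature implies unirationality, with no assumption on the volume. The quotients in Proposition \ref{metric} suggest a quantitative form of it.

\begin{question}
If $\bar\kappa(\omega)\ge2$, is there a dominant rational map $\P^n\dashrightarrow X$ whose degree is bounded in terms of $n$ and $v(\omega)$?
\end{question}

\end{document}
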